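\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{mathtools}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Fbar}{\overline{\mathbb{F}}_{p}}
\newcommand{\Fq}{\mathbb{F}_{q}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The stable rank of affine algebras over $\Fbar$]{The stable rank of affine algebras over $\Fbar$ and the elementary orbits of their unimodular rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

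\begin{abstract}
In this paper we show that, for an odd prime $p$, every affine algebra of dimension $d\geq5$ over $\Fbar$ has Bass stable rank exactly $d-1$. In particular, this determines the stable rank of $\Fbar[x_{1},\dots,x_{d}]$, and the bound $d$ of Vaserstein and Suslin is never attained in this range. We deduce the upper bound from the following result: over an affine $\Fbar$-algebra of dimension $d\geq4$, or a smooth one of dimension $d=3$, all unimodular rows of length $d$ lie in a single elementary orbit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem of the stable rank}

Let $A$ be a commutative ring. A row of elements of $A$ is \emph{unimodular} if its entries generate the unit ideal. We write $\Um_{n}(A)$ for the set of such rows of length $n$, and $E_{n}(A)$ for the group generated by the elementary matrices. A unimodular row $(a_{1},\dots,a_{n},a_{0})$ \emph{can be shortened} if
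\[
(a_{1}+\lambda_{1}a_{0},\dots,a_{n}+\lambda_{n}a_{0})\in\Um_{n}(A)
\]
for some $\lambda_{1},\dots,\lambda_{n}\in A$. The \emph{stable rank} $\sr(A)$ is the least $n\geq1$ for which every unimodular row of length $n+1$ can be shortened.

Bass \cite{Bass} introduced this invariant and proved $\sr(A)\leq\dim A+1$ for noetherian rings. For a polynomial ring over a field $k$, his bound is attained if $k\subset\mathbb{R}$ by Vaserstein \cite{Va71}, and if $k$ has sufficiently large transcendence degree by Suslin \cite{Su82}. On the other hand, Vaserstein and Suslin \cite[Corollary 17.3]{VS} showed in 1976 that
\begin{equation}
\sr(A)\leq\max(2,\dim A)\label{eq:VS}
\end{equation}
for every affine (that is, finitely generated) algebra $A$ over an algebraic extension of a finite field. To our knowledge, (\ref{eq:VS}) has remained the best upper bound over $\Fbar$, even for polynomial rings. The aim of this article is to find the exact value over $\Fbar$.

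\subsection{Unimodular rows over $\Fbar$ and their consequences}

Our first result concerns rows whose length equals the dimension.

\begin{thm*}[see Theorem \ref{thm:rows}]
Let $p$ be odd and $A$ an affine $\Fbar$-algebra of dimension $d$. Assume that $d\geq4$, or that $d=3$ and $A$ is smooth. Then $E_{d}(A)$ acts transitively on $\Um_{d}(A)$.
\end{thm*}

Let us compare this with what was known. First, (\ref{eq:VS}) gives transitivity only from length $d+1$ on. Second, Fasel, Rao and Swan \cite{FRS} proved that $SL_{d}(A)$ acts transitively on $\Um_{d}(A)$ when $A$ is normal (smooth if $d=3$) over an algebraically closed field in which $(d-1)!$ is invertible; see also \cite{Sharma} for algebras over $\Fbar$. Their proof rests on the divisibility of a certain group of elementary orbits, and our theorem says that this group is zero over $\Fbar$. Third, the theorem lowers (\ref{eq:VS}) by one, and the new bound is exact for every algebra.

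\begin{thm*}[see Theorem \ref{thm:main}]
Let $p$ be odd and $A$ an affine $\Fbar$-algebra of dimension $d\geq5$. Then
\[
\sr(A)=d-1.
\]
In particular, $\sr(\Fbar[x_{1},\dots,x_{d}])=d-1$ for $d\geq5$.
\end{thm*}

By the stability theorems of Bass and Vaserstein \cite{Bass,Va69}, it follows that $SL_{d-1}(A)\to SK_{1}(A)$ is surjective and $SL_{d}(A)/E_{d}(A)\to SK_{1}(A)$ is bijective for all such $A$, with no condition on the singularities.

\subsection{Basic idea of the proof}

By \cite{RvdK,FRS}, the elementary orbits of rows of length three on a smooth affine threefold $T$ over $\Fbar$ are classified by $H^{2}(T,\mathcal{K}_{3})$. Cohomology with finite coefficients shows that this group is torsion free, but says nothing about its rank. To see that it is also torsion, we need the corresponding statement for $H^{1}(X,\mathcal{K}_{2})$ of a smooth projective surface $X$. This is an instance of Parshin's conjecture. The published cases that we know of, which go back to Soul\'e \cite{Soule}, require the motive of $X$ to be finite dimensional (see \cite{Geisser}). Since we have no control over $X$, we give a direct proof.

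A real-valued homomorphism on $H^{1}(X,\mathcal{K}_{2})$ is represented by a function $\varphi(D,P)$ of a curve $D$ and a point $P\in D$, subject to linear equations
\[
\sum_{P\in D\cap D'}\varphi(D,P)=\sum_{P\in D\cap D'}\varphi(D',P).
\]
We keep only the equations in which all the curves and points are defined over a large finite field $\Fq$. A second moment estimate then forces $\varphi(D,P)$ to be independent of $D$, which means that the homomorphism is zero. The idea of killing cohomology with real coefficients by a spectral gap is due to Garland \cite{Garland}.

The lower bound is modelled on Vaserstein's argument over $\mathbb{R}$, which uses the fact that a sphere is not a retract of the ball. We replace the sphere by an affine variety with an \'etale cover that splits completely at infinity, and the topological degree by a reciprocity law. Completely split covers come from Saito's class field theory \cite{Saito}, and the use of the residue fields at infinity to detect rows goes back to Mohan Kumar \cite{MK}.

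\subsection{Structure of the article}

The article has two parts, which are independent until the last section. Part \ref{part:cycles} proves the vanishing of $H^{2}(T,\mathcal{K}_{3})$. Section \ref{sec:setup} contains the definitions and a counting lemma, Section \ref{sec:surfaces} treats projective surfaces, and Section \ref{sec:threefolds} treats affine threefolds. Part \ref{part:rank} is about unimodular rows. In Section \ref{sec:lower} we construct a row that cannot be shortened, and in Section \ref{sec:proofs} we prove the two theorems above.

\part{\label{part:cycles}Cycles on surfaces and threefolds over $\Fbar$}

Throughout this part, $k=\Fbar$ and $p$ is any prime.

\section{\label{sec:setup}Cycles, potentials and split curves}

\subsection{The group $G(V)$}

\begin{defn}
For a quasi-projective $k$-scheme $V$, we denote by $G(V)$ the homology of the complex
\[
\bigoplus_{S}K_{2}(k(S))\xrightarrow{\ \partial\ }\bigoplus_{C}k(C)^{\times}\xrightarrow{\ \dv\ }\bigoplus_{P}\mathbb{Z},
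\]
where $S$, $C$ and $P$ run over the integral closed subschemes of $V$ of dimension $2$, $1$ and $0$, and $\partial$ is the tame symbol. We write an element of the middle term as $\sum_{i}(C_{i},u_{i})$ and call it a \emph{chain}. A chain killed by $\dv$ is called a \emph{cycle}.
\end{defn}

This complex is compatible with proper push-forward and with restriction to open subschemes \cite{Rost}. If $V$ is smooth of pure dimension $d$, the Gersten resolution \cite{Quillen} and the coniveau spectral sequence for motivic cohomology give
\begin{equation}
G(V)\simeq H^{d-1}(V,\mathcal{K}_{d})\simeq H^{2d-1}(V,\mathbb{Z}(d)).\label{eq:ident}
\end{equation}

\subsection{Potentials}

Let $X$ be a smooth connected projective surface over $k$. By a \emph{smooth curve} we mean a smooth connected closed curve in $X$. Fix a homomorphism
\[
\varphi:\bigoplus_{C}k(C)^{\times}\longrightarrow\mathbb{R}
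\]
that vanishes on $\partial K_{2}(k(X))$.

Let $C$ be a smooth curve. Since $k^{\times}$ and ${\rm Pic}^{0}(C)(k)$ are torsion groups, the restriction of $\varphi$ to $k(C)^{\times}$ factors through the principal divisors and extends uniquely to the divisors of degree zero.

\begin{defn}
A \emph{potential} on $C$ is a function $\varphi(C,\cdot):C(k)\to\mathbb{R}$ such that $\varphi$ takes the value $\sum_{P}\ord_{P}(u)\varphi(C,P)$ on the chain $(C,u)$ for all $u\in k(C)^{\times}$.
\end{defn}

By the preceding remark, a potential exists and is unique up to an additive constant. We choose one on each smooth curve. For distinct smooth curves $C$ and $D$, put
\[
b(C,D)\coloneqq\sum_{P\in C\cap D}(C\cdot D)_{P}\,\bigl(\varphi(C,P)-\varphi(D,P)\bigr)=-b(D,C).
\]

\begin{lem}
\label{lem:recip}Let $\sum_{i}m_{i}C_{i}$ and $\sum_{j}n_{j}D_{j}$ be principal divisors, where all the $C_{i}$ and $D_{j}$ are distinct smooth curves. Then
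\[
\sum_{i,j}m_{i}n_{j}b(C_{i},D_{j})=0.
\]
\end{lem}

\begin{proof}
Write the divisors as $\dv(f)$ and $\dv(g)$. Up to sign, $\partial\{f,g\}$ is $\sum_{i}m_{i}(C_{i},g|_{C_{i}})-\sum_{j}n_{j}(D_{j},f|_{D_{j}})$. Apply $\varphi$.
\end{proof}

\subsection{Counting split curves}

Let $L$ be a line bundle on $X$ such that
\begin{equation}
H^{0}(X,L)\to H^{0}(\xi,L|_{\xi})\ \text{is surjective for every finite subscheme }\xi\text{ of length}\leq6.\label{eq:sep}
\end{equation}
Every sufficiently high power of an ample line bundle has this property. It implies that $L$ is very ample and that $L\cdot C\geq5$ for every smooth curve $C$. Put $r\coloneqq\dim|L|$ and $N\coloneqq L\cdot L$. Let $\cS\subset|L|$ be the open set of smooth members; these are connected because $L$ is ample.

Fix also a finite set $\mathcal{C}$ of smooth curves, and models of $X$, $L$ and the curves in $\mathcal{C}$ over a finite field $\mathbb{F}_{q_{0}}$. Below, $q$ runs over the powers of $q_{0}$. The symbols $O$ and $o$ refer to $q\to\infty$, and the estimates depend only on these models.

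\begin{defn}
Let $C$ be a smooth curve defined over $\Fq$. We say that $D\in\cS(\Fq)$ \emph{splits on} $C$ if $D\neq C$ and $D$ meets $C$ transversally and only in $\Fq$-rational points.
\end{defn}

\begin{lem}
\label{lem:count}Let $\Sigma\subset X(\Fq)$ be a set of $j\in\{1,2\}$ points, and let $C_{1},\dots,C_{e}$ be $e\in\{0,1,2\}$ distinct curves in $\cS(\Fq)\cup\mathcal{C}$. Put $n_{i}\coloneqq L\cdot C_{i}-\#(\Sigma\cap C_{i})$. Then the number of $D\in\cS(\Fq)$ that contain $\Sigma$ and split on every $C_{i}$ is
\[
q^{r-j}\Bigl(\prod_{i=1}^{e}\frac{1}{n_{i}!}+o(1)\Bigr),
\]
uniformly in $\Sigma$ and the $C_{i}$.
\end{lem}

\begin{proof}
Let $H\simeq\mathbb{P}^{r-j}$ be the space of members of $|L|$ through $\Sigma$, and let $U\subset H$ be the open set of smooth members that are transversal to every $C_{i}$. By (\ref{eq:sep}), being singular at a given point outside $\Sigma$ imposes three conditions on $H$, and being tangent to $C_{i}$ there imposes two. At a point of $\Sigma$, each of these imposes at least one condition. Hence $U\neq\emptyset$.

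The variety $I_{i}\coloneqq\{(D,Q)\in H\times(C_{i}\setminus\Sigma)\mid Q\in D\}$ is a projective bundle over $C_{i}\setminus\Sigma$, so it is smooth. Over $U$ it is finite \'etale of degree $n_{i}\geq3$. Let $M\subset\prod_{i}\mathfrak{S}_{n_{i}}$ be the geometric monodromy group of these covers. We show that $M=\prod_{i}\mathfrak{S}_{n_{i}}$, following the method of \cite{Harris}.

The triples $(D,Q,Q')$, where $Q\neq Q'$ lie on $C_{i}\setminus\Sigma$ and $D\in H$ contains both, form a projective bundle over an irreducible variety. So $M$ acts doubly transitively on the fibre of $I_{i}$.

Next, take a point $Q\in C_{i}$ that lies neither in $\Sigma$ nor on the other curve. Let $D_{0}$ be general among the members of $H$ that are tangent to $C_{i}$ at $Q$. By (\ref{eq:sep}) and the same count of conditions, $(D_{0}\cdot C_{i})_{Q}=2$, and all the other intersections of $D_{0}$ with $C_{1},\dots,C_{e}$ are transversal. Over the strict henselization of $H$ at $D_{0}$, the transversal points give sections of our covers. The point $Q$ gives a piece of degree two, which is irreducible because $I_{i}$ is smooth. Thus $M$ contains an element that is a transposition in $\mathfrak{S}_{n_{i}}$ and trivial in the other factor. By double transitivity, its conjugates generate $\mathfrak{S}_{n_{i}}$.

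Therefore the variety $\widetilde{U}$ of members $D\in U$ together with an ordering of each set $(D\cap C_{i})\setminus\Sigma$ is geometrically irreducible of dimension $r-j$. The Lang--Weil estimate \cite{LW} gives $\#\widetilde{U}(\Fq)=q^{r-j}(1+O(q^{-1/2}))$. The error is uniform, because the varieties $\widetilde{U}$ are fibres of finitely many morphisms between $\mathbb{F}_{q_{0}}$-schemes of finite type. Finally, $\#\widetilde{U}(\Fq)$ is $\prod_{i}n_{i}!$ times the number in the statement.
\end{proof}

For $D,D'\in\cS(\Fq)$, put $s(D,D')=1$ if $D'$ splits on $D$, and $s(D,D')=0$ otherwise. This function is symmetric. Put $\delta_{j}\coloneqq1/(N-j)!$.

\begin{lem}
\label{lem:expander}Let $\Sigma\subset X(\Fq)$ be a set of $j\in\{1,2\}$ points and $\cS_{\Sigma}\coloneqq\{D\in\cS(\Fq)\mid\Sigma\subset D\}$. For all functions $x,y:\cS_{\Sigma}\to\mathbb{R}$, we have
\[
\Bigl|\sum_{D,D'\in\cS_{\Sigma}}\bigl(s(D,D')-\delta_{j}\bigr)x(D)y(D')\Bigr|\leq o(q^{r-j})\sum_{D\in\cS_{\Sigma}}\bigl(x(D)^{2}+y(D)^{2}\bigr),
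\]
uniformly in $\Sigma$, $x$ and $y$.
\end{lem}

\begin{proof}
Let $R$ be the symmetric matrix $(s(D,D')-\delta_{j})_{D,D'\in\cS_{\Sigma}}$. By Lemma \ref{lem:count} with $e=0,1,2$, each off-diagonal entry of $R^{2}$ is
\[
q^{r-j}\bigl(\delta_{j}^{2}-2\delta_{j}^{2}+\delta_{j}^{2}+o(1)\bigr)=o(q^{r-j}).
\]
The diagonal entries and the size of the matrix are $O(q^{r-j})$. So in each row of $R^{2}$ the absolute values of the entries add up to $o(q^{2(r-j)})$. Hence the operator norm of $R$ is $o(q^{r-j})$.
\end{proof}

\section{\label{sec:surfaces}Cycles on projective surfaces}

\subsection{The statement and an outline of the proof}

\begin{thm}
\label{thm:surface}Let $X$ be a smooth connected projective surface over $k$, and $z=\sum_{i}(C_{i},u_{i})$ a cycle in which all the $C_{i}$ are smooth. Then the class of $z$ in $G(X)$ is torsion.
\end{thm}

An element of infinite order in ${\rm coker}(\partial)$ is detected by a homomorphism to $\mathbb{R}$. So it suffices to show that $\varphi(z)=0$ for every $\varphi$ as in Section \ref{sec:setup}. We fix $\varphi$, and we choose $L$ satisfying (\ref{eq:sep}) such that every $L(-C_{i})$ is very ample. In Step 1 we show that the potentials on the curves in $\cS$ are the restrictions of a single function $\psi$ on $X(k)$. In Step 2 we extend this to the curves $C_{i}$. We begin by fixing the additive constants.

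\begin{lem}
\label{lem:normalize}The potentials on the curves in $\cS(k)$ can be chosen so that $b(D,D')=0$ for all distinct $D,D'\in\cS(k)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:recip}, the difference $b(D_{1},D')-b(D_{2},D')$ does not depend on $D'\in\cS(k)\setminus\{D_{1},D_{2}\}$. Since $\cS(k)$ is infinite, there are functions $a$ and $a'$ with $b(D,D')=a(D)+a'(D')$ for $D\neq D'$. By antisymmetry, $(a+a')(D)=-(a+a')(D')$ for all $D\neq D'$, and hence $a'=-a$. Now subtract $a(D)/N$ from $\varphi(D,\cdot)$.
\end{proof}

We use this normalization in the rest of the section.

\subsection{Step 1: the potentials on the curves in $\cS$}

\begin{prop}
\label{prop:step1}There is a function $\psi:X(k)\to\mathbb{R}$ such that $\varphi(D,P)=\psi(P)$ for all $D\in\cS(k)$ and $P\in D(k)$.
\end{prop}

\begin{proof}
Let $q$ be large. In this proof, $P$ and $Q$ run over $X(\Fq)$, and $D$ and $D'$ run over $\cS(\Fq)$. Let $\psi_{q}(P)$ be the average of $\varphi(D,P)$ over the curves $D\ni P$, which exist by Lemma \ref{lem:count}. For $P\in D$, put $h(D,P)\coloneqq\varphi(D,P)-\psi_{q}(P)$, so that
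\begin{equation}
\sum_{D\ni P}h(D,P)=0\qquad\text{for every }P.\label{eq:mean}
\end{equation}
Put $\|h\|^{2}\coloneqq\sum_{D}\sum_{P\in D}h(D,P)^{2}$. It is enough to prove $h=0$ for all large $q$, since any two curves and a point are defined over arbitrarily large $\Fq$.

If $s(D,D')=1$, then Lemma \ref{lem:normalize} gives
\[
\sum_{Q\in D\cap D'}h(D,Q)=\sum_{Q\in D\cap D'}h(D',Q).
\]
We multiply this by $\sum_{P\in D\cap D'}h(D,P)$, sum over all such pairs $(D,D')$, and separate the terms with $P=Q$. The result is
\begin{equation}
T_{1}+T_{2}=T_{3}+T_{4},\label{eq:moment}
\end{equation}
where
\begin{align*}
T_{1} & =\sum_{P}\sum_{D,D'\ni P}s(D,D')h(D,P)^{2}, & T_{2} & =\sum_{P\neq Q}\sum_{D,D'\ni P,Q}s(D,D')h(D,P)h(D,Q),\\
T_{3} & =\sum_{P}\sum_{D,D'\ni P}s(D,D')h(D,P)h(D',P), & T_{4} & =\sum_{P\neq Q}\sum_{D,D'\ni P,Q}s(D,D')h(D,P)h(D',Q).
\end{align*}
We estimate the four sums in turn, using the uniform bound $\#D(\Fq)=O(q)$.

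In $T_{1}$ and $T_{2}$, we carry out the sum over $D'$ by Lemma \ref{lem:count}. This gives
\begin{equation}
T_{1}=(\delta_{1}+o(1))\,q^{r-1}\|h\|^{2}\label{eq:T1}
\end{equation}
and
\[
T_{2}=q^{r-2}\sum_{D}\sum_{\substack{P,Q\in D\\ P\neq Q}}(\delta_{2}+o(1))\,h(D,P)h(D,Q).
\]
For a fixed $D$, we have $\sum_{P\neq Q}h(D,P)h(D,Q)\geq-\sum_{P}h(D,P)^{2}$. By the Cauchy--Schwarz inequality, we also have $\sum_{P,Q}|h(D,P)h(D,Q)|\leq O(q)\sum_{P}h(D,P)^{2}$. Therefore
\begin{equation}
T_{2}\geq-o(q^{r-1})\|h\|^{2}.\label{eq:T2}
\end{equation}

For $T_{3}$, we apply Lemma \ref{lem:expander} with $\Sigma=\{P\}$. The term with $\delta_{1}$ vanishes by (\ref{eq:mean}), so
\begin{equation}
|T_{3}|\leq o(q^{r-1})\|h\|^{2}.\label{eq:T3}
\end{equation}

For $T_{4}$, put $g(P,Q)\coloneqq\sum_{D\ni P,Q}h(D,P)$. Lemma \ref{lem:expander} with $\Sigma=\{P,Q\}$ gives
\[
\Bigl|T_{4}-\delta_{2}\sum_{P\neq Q}g(P,Q)g(Q,P)\Bigr|\leq o(q^{r-2})\sum_{P\neq Q}\sum_{D\ni P,Q}h(D,P)^{2}\leq o(q^{r-1})\|h\|^{2}.
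\]
Fix $P$. The $\Fq$-rational members of $|L|$ through $P$ form a projective space $\mathbb{P}^{r-1}(\Fq)$, and we extend $h(\cdot,P)$ to it by zero. By (\ref{eq:sep}), distinct points $Q\neq P$ define distinct hyperplanes of this space. Each of its elements lies on $\frac{q^{r-1}-1}{q-1}$ rational hyperplanes, and any two distinct elements lie on $\frac{q^{r-2}-1}{q-1}$ of them. Summing over all rational hyperplanes $\Pi$ and using (\ref{eq:mean}), we get
\[
\sum_{Q\neq P}g(P,Q)^{2}\leq\sum_{\Pi}\Bigl(\sum_{D\in\Pi}h(D,P)\Bigr)^{2}=q^{r-2}\sum_{D\ni P}h(D,P)^{2}.
\]
Hence $\bigl|\sum_{P\neq Q}g(P,Q)g(Q,P)\bigr|\leq q^{r-2}\|h\|^{2}$, and
\begin{equation}
|T_{4}|\leq o(q^{r-1})\|h\|^{2}.\label{eq:T4}
\end{equation}

Substituting (\ref{eq:T1})--(\ref{eq:T4}) into (\ref{eq:moment}), we obtain $(\delta_{1}-o(1))\|h\|^{2}\leq0$. Thus $h=0$ for all large $q$.
\end{proof}

\subsection{Step 2: the potentials on the other curves and the proof of Theorem \ref{thm:surface}}

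\begin{prop}
\label{prop:step2}Let $C$ be a smooth curve such that $L(-C)$ is very ample. Then $\varphi(C,\cdot)-\psi$ is constant on $C(k)$.
\end{prop}

\begin{proof}
Take a smooth curve $C'\in|L(-C)|$ different from $C$. Since $C'$ can be chosen to avoid any two given points, it suffices to prove constancy on $C\setminus C'$. Put $W\coloneqq(C\cup C')\setminus(C\cap C')$. Define a function $\alpha$ on $W(k)$ by $\alpha=\varphi(C,\cdot)-\psi$ on $C\setminus C'$ and $\alpha=\varphi(C',\cdot)-\psi$ on $C'\setminus C$.

We apply Lemma \ref{lem:recip} to $C+C'-D_{1}$ and $D_{2}-D_{3}$, where $D_{1},D_{2},D_{3}\in\cS(k)$ are distinct. By Lemma \ref{lem:normalize}, it shows that $b(C,D)+b(C',D)$ is a constant $\kappa$ independent of $D\in\cS(k)$. Let $\mathcal{D}$ be the set of $D\in\cS(\Fq)$ that split on $C$ and $C'$ and avoid $C\cap C'$. Then Proposition \ref{prop:step1} gives
\begin{equation}
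\sum_{Q\in D\cap W}\alpha(Q)=\kappa\qquad(D\in\mathcal{D}).\label{eq:kappa}
\end{equation}
For a given $q$, we subtract a constant from $\alpha$ on each of the two components of $W$ so that its sum over the $\Fq$-points of that component is zero. Then (\ref{eq:kappa}) still holds with a new $\kappa$. Let $m$ be the maximum of $|\alpha|$ on $W(\Fq)$.

For distinct $P,Q\in W(\Fq)$, let $\rho(P,Q)$ be the proportion of the curves in $\mathcal{D}$ through $P$ that also contain $Q$. We use Lemma \ref{lem:count} with $\mathcal{C}=\{C,C'\}$, for $\Sigma=\{P\}$ and for $\Sigma=\{P,Q\}$. Discarding the curves that meet $C\cap C'$ changes the counts only by $O(q^{r-j-1})$. Hence
\[
\rho(P,Q)=q^{-1}(\nu+o(1)),
\]
where the integer $\nu$ depends only on the components of $W$ that contain $P$ and $Q$. Averaging (\ref{eq:kappa}) over the curves through $P$, we find
\[
|\alpha(P)-\kappa|=\Bigl|\sum_{Q\neq P}\rho(P,Q)\alpha(Q)\Bigr|\leq o(1)\,m
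\]
for all $P\in W(\Fq)$. Since $\alpha$ has mean zero, this gives $|\kappa|\leq o(1)m$, and then $m\leq o(1)m$. So $m=0$ for large $q$. Thus the original $\alpha$ is constant on $(C\setminus C')(\Fq)$ for all large $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Each $\dv(u_{i})$ has degree zero, so Proposition \ref{prop:step2} gives
\[
\varphi(z)=\sum_{P\in X(k)}\psi(P)\sum_{i\,:\,P\in C_{i}}\ord_{P}(u_{i}).
\]
The inner sums vanish because $z$ is a cycle.
\end{proof}

\section{\label{sec:threefolds}Cycles on affine threefolds}

\subsection{The statement and a Bertini lemma}

\begin{thm}
\label{thm:threefold}For every smooth connected affine threefold $T$ over $k$, we have $G(T)=0$.
\end{thm}

We prove separately that $G(T)$ is torsion and that it is torsion free. The following form of Swan's Bertini theorem \cite{Swan} will also be used in Section \ref{sec:proofs}.

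\begin{lem}
\label{lem:bertini}Let $A$ be an affine $k$-algebra, $a\in A$, and $I\subset A$ an ideal such that $\Spec A\setminus V(I)$ is smooth. Then there is a finite dimensional subspace $\Lambda\subset I$ that generates $I$ and has the following property. For general $\lambda\in\Lambda$, the scheme $V(a+\lambda)\setminus V(I)$ is smooth of dimension less than $\dim A$.
\end{lem}

\begin{proof}
Let $g_{i}$ be generators of the ideal $I$ and $t_{j}$ generators of the algebra $A$. Let $\Lambda$ be the span of the $g_{i}$ and the $g_{i}t_{j}$. For a closed point $x\notin V(I)$, the map $\Lambda\to A/\mathfrak{m}_{x}^{2}$ is surjective, so the condition $a+\lambda\in\mathfrak{m}_{x}^{2}$ has codimension $1+\dim_{x}\Spec A$ in $\Lambda$. Hence a general $\lambda$ satisfies it at no such $x$.
\end{proof}

\subsection{Step 1: $G(T)$ is torsion}

\begin{lem}
\label{lem:torsion}The class of every cycle $z=\sum_{i}(C_{i},u_{i})$ on $T$ is torsion.
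\end{lem}

\begin{proof}
We may assume $z\neq0$. Apply Lemma \ref{lem:bertini} with $a=0$ and with $I$ the ideal of the reduced curve $\bigcup_{i}C_{i}$. On each $C_{i}$ choose a smooth point of this curve. Since $\Lambda$ generates $I$, a general $\lambda$ has non-zero differential at these points. Then $S=V(\lambda)$ is a hypersurface with finitely many singular points, so it is a normal affine surface containing all the $C_{i}$. By treating its connected components separately, we may assume that $S$ is connected.

Let $\overline{S}$ be the normalization of the closure of $S$ in a projective space, for a closed embedding of $S$ in an affine space. The boundary $\overline{S}\setminus S$ supports an ample divisor, so it is connected \cite[III.7.9]{Hartshorne}. Choose a projective resolution $\pi:X\to\overline{S}$ such that the following curves are smooth: the strict transforms $\widetilde{C}_{i}$ of the closures of the $C_{i}$, the curves contracted by $\pi$, and the components of $\Delta\coloneqq\pi^{-1}(\overline{S}\setminus S)$. The fibres of $\pi$ are connected, and hence so is $\Delta$.

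Put $\widetilde{z}\coloneqq\sum_{i}(\widetilde{C}_{i},u_{i})$. Since $z$ is a cycle, the part of $\dv(\widetilde{z})$ in any fibre over $S$ has degree zero. The total degree is zero, so the part in $\Delta$ also has degree zero. On a connected union of smooth projective curves, a zero-cycle of degree zero is a sum of divisors of degree zero on the components, and over $k$ each of these has a principal multiple. So there are an integer $m\geq1$ and a chain $w$, supported on $\Delta$ and the contracted curves, such that $m\widetilde{z}+w$ is a cycle.

By Theorem \ref{thm:surface}, this cycle is torsion in $G(X)$. Restricting it to $\pi^{-1}(S)$ and pushing forward to $T$, we obtain $mz$. Hence $z$ is torsion in $G(T)$.
\end{proof}

\subsection{Step 2: $G(T)$ is torsion free}

\begin{lem}
\label{lem:torsionfree}For every prime $\ell$, the group $G(T)$ has no element of order $\ell$.
\end{lem}

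\begin{proof}
By (\ref{eq:ident}), the $\ell$-torsion subgroup of $G(T)\simeq H^{5}(T,\mathbb{Z}(3))$ is a quotient of the motivic cohomology group $H^{4}(T,\mathbb{Z}/\ell(3))$. We show that the latter is zero.

Let $\ell\neq p$. By the Beilinson--Lichtenbaum theorem \cite{Voevodsky}, the map $H^{i}(T,\mathbb{Z}/\ell(n))\to H_{\text{\'et}}^{i}(T,\mu_{\ell}^{\otimes n})$ is injective for $i\leq n+1$. Moreover $H_{\text{\'et}}^{4}(T,\mu_{\ell}^{\otimes3})=0$, because $T$ is affine of dimension three over an algebraically closed field.

Let $\ell=p$. By Geisser and Levine \cite{GL}, we have $\mathbb{Z}/p(3)\simeq\Omega_{\log}^{3}[-3]$ in the Zariski topology. Hence
\[
H^{4}(T,\mathbb{Z}/p(3))=H_{{\rm Zar}}^{1}(T,\Omega_{\log}^{3})\subset H_{\text{\'et}}^{1}(T,\Omega_{\log}^{3}).
\]
Let $\mathsf{C}$ be the Cartier operator. The sequence of \'etale sheaves
\[
0\to\Omega_{\log}^{3}\to\Omega^{3}\xrightarrow{\ \mathsf{C}-1\ }\Omega^{3}\to0
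\]
is exact \cite{Milne}. Since $T$ is affine, it remains to prove that $\mathsf{C}-1$ is surjective on $H^{0}(T,\Omega^{3})$.

Choose a normal projective compactification of $T$. For $m\geq0$, let $V_{m}\subset H^{0}(T,\Omega^{3})$ be the space of forms with poles of order at most $m$ along every boundary divisor. These spaces are finite dimensional and exhaust $H^{0}(T,\Omega^{3})$. They are stable under $\mathsf{C}$, since $\mathsf{C}(y^{-m}\eta)=y^{-m}\mathsf{C}(y^{(p-1)m}\eta)$ for a local equation $y$ of a boundary divisor. As $\mathsf{C}$ is $p^{-1}$-linear and $k$ is algebraically closed, $V_{m}$ is the direct sum of a subspace on which $\mathsf{C}$ is nilpotent and a subspace with a basis fixed by $\mathsf{C}$. On the first, $\mathsf{C}-1$ is invertible. On the second, it acts on each coordinate by $c\mapsto c^{1/p}-c$, which is surjective.
\end{proof}

Theorem \ref{thm:threefold} follows from Lemmas \ref{lem:torsion} and \ref{lem:torsionfree}.

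\part{\label{part:rank}Unimodular rows and the stable rank}

In this part we use three elementary properties of the stable rank \cite{Bass,Va71}. If $n\geq\sr(A)$, then every unimodular row of length $n+1$ can be shortened. For the same $n$, the group $E_{n+1}(A)$ acts transitively on $\Um_{n+1}(A)$. Finally, $\sr(A/I)\leq\sr(A)$ for every ideal $I$.

\section{\label{sec:lower}A row that cannot be shortened}

The notation of this section is independent of Part \ref{part:cycles}. Let $k$ be any field and $K\coloneqq k(s_{1},s_{2})$ the rational function field in two variables. Fix an integer $n\geq2$ and a prime $\ell\geq5$ that is invertible in $k$.

\subsection{A cover that splits at infinity}

Let $C$ be the smooth projective curve over $K$ with equation
\[
y^{\ell}=w(w-1)(w-s_{1}).
\]
The map $w:C\to\mathbb{P}^{1}$ is totally ramified over $0$, $1$, $s_{1}$ and $\infty$. Let $c_{1},c_{2}\in C(K)$ be the points over $1$ and $s_{1}$. The divisor of $w$ is divisible by $\ell$, so adjoining an $\ell$-th root of $w$ gives a $\mu_{\ell}$-torsor $\widetilde{C}\to C$.

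\begin{defn}
Let $\overline{X}$ be the quotient of $\widetilde{C}^{\,n-1}$ by the diagonal action of $\mu_{\ell}$, and let ${\rm pr}_{1},\dots,{\rm pr}_{n-1}:\overline{X}\to C$ be the maps induced by the projections. We put
\[
X\coloneqq\overline{X}\setminus\bigcup_{j}{\rm pr}_{j}^{-1}(c_{1}),
\]
and we denote by $o\in X(K)$ the image of $c_{2}$ under the diagonal map $C=\widetilde{C}/\mu_{\ell}\to\overline{X}$.
\end{defn}

The variety $\overline{X}$ is finite \'etale over $C^{n-1}$. So it is smooth and projective of pure dimension $n-1$, and $X$ is affine. For a field $K'\supset K$ and $x\in\overline{X}(K')$, let $\chi(x)\in K'^{\times}/K'^{\times\ell}$ be the class of the fibre of the torsor $\widetilde{C}^{\,n-1}\to\overline{X}$. This torsor is the pull-back of $\widetilde{C}\to C$ by each of the maps ${\rm pr}_{j}$. Hence
\begin{equation}
\chi(o)=s_{1},\qquad\chi(x)=1\quad\text{for }x\notin X(K').\label{eq:chi}
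\end{equation}

\begin{lem}
\label{lem:weil}Let $\Gamma$ be a regular integral projective curve over $K$, $x:\Gamma\to\overline{X}$ a morphism, and $u,\tau\in K(\Gamma)^{\times}$. Then
\[
\sum_{Q}N_{K(Q)/K}\bigl\{\partial_{Q}\{u,\tau\},\chi(x(Q))\bigr\}=0\quad\text{in }K_{2}(K)/\ell,
\]
where $Q$ runs over the closed points of $\Gamma$ and $\partial_{Q}$ is the tame symbol.
\end{lem}

\begin{proof}
Let $\omega\in K(\Gamma)^{\times}$ represent the value of $\chi$ at the generic point. Over the local ring at $Q$, the torsor is given by a unit, which agrees with $\omega$ up to an $\ell$-th power and reduces to $\chi(x(Q))$. So, modulo $\ell$ and up to a sign independent of $Q$, the summand is the norm of the residue of $\{u,\tau,\omega\}\in K_{3}^{M}(K(\Gamma))$. The sum of these norms is zero by the reciprocity law for Milnor $K$-theory \cite[Proposition 2.2]{Rost}.
\end{proof}

\subsection{The polynomial $f$ and the obstruction to shortening}

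Embed $X$ in an affine space with $o$ at the origin, and let $\phi_{1},\dots,\phi_{n-1}\in\mathcal{O}(X)$ be general linear forms. Since $K$ is infinite, we can arrange that they are local coordinates at $o$ and define a finite morphism $X\to\mathbb{A}^{n-1}$. Their zero scheme $Z$ is finite, and it is reduced at $o$. Choose $\phi_{n}\in\mathcal{O}(X)$ with value $s_{2}$ at $o$ and value $1$ at the other points of $Z$. The morphism
\[
\phi=(\phi_{1},\dots,\phi_{n}):X\to\mathbb{A}_{K}^{n}
\]
is finite, so its image is closed, and this image does not contain the origin. We fix $f\in K[x_{1},\dots,x_{n}]$ such that $f\circ\phi=0$ and $f(0)=1$.

\begin{prop}
\label{prop:noretract}Let $B\supset K[x_{1},\dots,x_{n}]$ be a domain that is generated by fewer than $\ell$ elements as a $K[x_{1},\dots,x_{n}]$-module. Then the unimodular row $(x_{1},\dots,x_{n},f)$ cannot be shortened over $B$.
\end{prop}

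\begin{proof}
Put $Y\coloneqq\Spec B$, and let $\pi:Y\to\mathbb{A}^{n}$ be the corresponding finite surjective morphism. Suppose that the functions $v_{i}=x_{i}+\lambda_{i}f$ $(1\leq i\leq n)$ have no common zero on $Y$.

On $X\times_{\mathbb{A}^{n}}Y$ we have $f=0$, and hence
\begin{equation}
v_{i}=\phi_{i}\qquad(1\leq i\leq n).\label{eq:vphi}
\end{equation}
This scheme surjects onto $X$, so $v_{1}\neq0$ in $B$. Therefore $\pi(V(v_{1}))$ is a proper closed subset of $\mathbb{A}^{n}$, and we can choose $b\in K^{n}$ outside it. Consider the closed subscheme
\[
W\coloneqq\bigl\{(x,t,y)\in X\times\mathbb{A}^{1}\times Y\ \big|\ \pi(y)=t\phi(x)+(1-t)b,\ \ v_{1}(y)=\cdots=v_{n-1}(y)=0\bigr\}.
\]
It is finite over $X\times\mathbb{A}^{1}$. It is cut out by $2n-1$ equations in a scheme of pure dimension $2n$, so all its components have dimension at least one. By the choice of $b$, it has no point with $t=0$. By (\ref{eq:vphi}), its fibre at $t=1$ is the finite scheme $Z\times_{\mathbb{A}^{n}}Y$. The part of this fibre over $o$ is $\pi^{-1}(\phi(o))$, which is non-empty and has degree less than $\ell$ over $K$.

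Let $\Gamma_{0}$ be a reduced irreducible component of $W$ through a point with $(x,t)=(o,1)$. Since the fibre at $t=1$ is finite, $\Gamma_{0}$ is a curve on which $t$ is not constant. Let $\Gamma$ be its regular projective model, and extend $x$ to a morphism $\Gamma\to\overline{X}$. We apply Lemma \ref{lem:weil} to
\[
u=v_{n},\qquad\tau=\frac{t-1}{t}.
\]
Note that $u$ and $t$ are units on $\Gamma_{0}$. The closed points $Q\in\Gamma$ fall into three classes.
\begin{enumerate}
\item $Q$ does not lie over $\Gamma_{0}$. Since $\Gamma_{0}$ is finite over $X\times\mathbb{A}^{1}$, either $x(Q)\notin X$ or $t(Q)=\infty$. In the first case $\chi(x(Q))=1$ by (\ref{eq:chi}). In the second case $\tau(Q)=1$, so $\partial_{Q}\{u,\tau\}=1$.
\item $Q$ lies over $\Gamma_{0}$ and $t(Q)\neq1$. Then $u$ and $\tau$ are units at $Q$, so $\partial_{Q}\{u,\tau\}=1$.
\item $Q$ lies over $\Gamma_{0}$ and $t(Q)=1$. Then $x(Q)\in Z$ and $\partial_{Q}\{u,\tau\}=\phi_{n}(x(Q))^{\ord_{Q}(t-1)}$. This equals $1$ unless $x(Q)=o$.
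\end{enumerate}
Thus the lemma says that $m\{s_{2},s_{1}\}=0$ in $K_{2}(K)/\ell$, where
\[
m=\sum_{\substack{Q\in\Gamma\\ (x,t)(Q)=(o,1)}}\ord_{Q}(t-1)\,[K(Q):K]=\sum_{\substack{\gamma\in\Gamma_{0}\\ (x,t)(\gamma)=(o,1)}}\dim_{K}\mathcal{O}_{\Gamma_{0},\gamma}/(t-1);
\]
for the second equality see \cite[Example 1.2.3]{Fulton}. The right-hand side is the degree of a non-empty closed subscheme of $\pi^{-1}(\phi(o))$, so $1\leq m<\ell$. However, the tame symbol at $s_{1}=0$ followed by the valuation at $s_{2}=0$ is a homomorphism $K_{2}(K)\to\mathbb{Z}$ that sends $\{s_{2},s_{1}\}$ to $\pm1$. This is a contradiction.
\end{proof}

\section{\label{sec:proofs}Proofs of the main theorems}

The link between Part \ref{part:cycles} and unimodular rows is the following known result. It is the only place where we need $p$ to be odd.

\begin{thm}[{\cite[Corollary 3.5]{RvdK}, \cite[Proposition 5.1]{FRS}}]
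\label{thm:FRS}Let $T=\Spec A$ be a smooth connected affine threefold over an algebraically closed field of characteristic different from $2$. Then the Vaserstein symbol is a bijection from $\Um_{3}(A)/E_{3}(A)$ to the elementary symplectic Witt group $W_{E}(A)$, and $W_{E}(A)\simeq H^{2}(T,\mathcal{K}_{3})$.
\end{thm}

We pass from smooth to singular algebras at the cost of one dimension, as Keshari and Sharma do in \cite{KS}.

\begin{thm}
\label{thm:rows}Let $p$ be odd and $A$ an affine $\Fbar$-algebra of dimension at most $n$. Assume that $n\geq4$, or that $n=3$ and $A$ is smooth. Then $E_{n}(A)$ acts transitively on $\Um_{n}(A)$.
\end{thm}

\begin{proof}
We use induction on $n$. If $n=3$, then $A$ is a product of smooth domains, and we may assume that it is a domain. The claim follows from (\ref{eq:VS}) if $\dim A\leq2$. If $\dim A=3$, it follows from Theorem \ref{thm:FRS}, (\ref{eq:ident}) and Theorem \ref{thm:threefold}.

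Let $n\geq4$ and $a=(a_{1},\dots,a_{n})\in\Um_{n}(A)$. Elementary matrices lift along surjective ring homomorphisms, and a row with a unit entry lies in the orbit of $e_{1}=(1,0,\dots,0)$. So we may assume that $A$ is reduced. Let $J$ be the ideal of the singular locus. Then $\dim A/J\leq n-1$, and $\sr(A/J)\leq n-1$ by (\ref{eq:VS}). Thus we may assume that $a\equiv e_{1}\pmod J$.

Put $I\coloneqq(a_{2},\dots,a_{n})\subset J$. Then $\Spec A\setminus V(I)$ is smooth, and $V(a_{1}+\lambda)$ is disjoint from $V(I)$ for all $\lambda\in I$. Adding an element of $I$ to $a_{1}$ does not change the orbit. By Lemma \ref{lem:bertini}, we may therefore assume that $A/(a_{1})$ is smooth of dimension at most $n-1$. By the induction hypothesis, an element of $E_{n-1}(A)$ carries $(a_{2},\dots,a_{n})$ to a row congruent to $(1,0,\dots,0)$ modulo $a_{1}$. After subtracting a multiple of $a_{1}$, the second entry of $a$ becomes $1$. Hence $a$ lies in the orbit of $e_{1}$.
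\end{proof}

\begin{prop}
\label{prop:lower}Let $A$ be an affine algebra of dimension $d\geq4$ over any field $k$. Then $\sr(A)\geq d-1$.
\end{prop}

\begin{proof}
By passing to a quotient, we may assume that $A$ is a domain. Put $n\coloneqq d-2$. By Noether normalization, $A$ is a finite module over a polynomial subring $k[s_{1},s_{2},x_{1},\dots,x_{n}]$. Choose a prime $\ell\geq5$ that is invertible in $k$ and exceeds the number of generators of this module. Let $K$ and $f$ be as in Section \ref{sec:lower}, and put $B\coloneqq A\otimes_{k[s_{1},s_{2}]}K$.

Since $f(0)=1$, there is a non-zero $c\in k[s_{1},s_{2}]$ such that $f_{c}\coloneqq f(cx_{1},\dots,cx_{n})$ has coefficients in $k[s_{1},s_{2}]$. The row $(x_{1},\dots,x_{n},f_{c})$ is unimodular over $A$. If it could be shortened, then so could $(cx_{1},\dots,cx_{n},f_{c})$ over $B$. This contradicts Proposition \ref{prop:noretract}, applied to the coordinates $cx_{1},\dots,cx_{n}$. Hence $\sr(A)\geq n+1=d-1$.
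\end{proof}

\begin{thm}
\label{thm:main}Let $p$ be odd and $A$ an affine $\Fbar$-algebra of dimension $d\geq5$. Then $\sr(A)=d-1$.
\end{thm}

\begin{proof}
Put $n\coloneqq d-1\geq4$. By Proposition \ref{prop:lower}, it remains to shorten a unimodular row $(a_{1},\dots,a_{n},a_{0})$. Write $a=(a_{1},\dots,a_{n})$. Let $\mathfrak{a}$ be the intersection of the minimal primes that do not contain $a_{0}$, with $\mathfrak{a}=A$ if there are none.

The algebra $A/(\mathfrak{a}+a_{0}A)$ has dimension at most $n$, and $a$ is unimodular over it. By Theorem \ref{thm:rows}, there are $\varepsilon\in E_{n}(A)$ and $\lambda\in A^{n}$ such that
\[
a+a_{0}\lambda\equiv e_{1}\varepsilon\pmod{\mathfrak{a}}.
\]
So $a+a_{0}\lambda$ is unimodular modulo every minimal prime that does not contain $a_{0}$. Modulo a minimal prime that contains $a_{0}$, it equals $a$ and is again unimodular. Therefore $a+a_{0}\lambda\in\Um_{n}(A)$.
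\end{proof}

\begin{rem}
For $d=4$, Proposition \ref{prop:lower} and (\ref{eq:VS}) give $\sr(A)\in\{3,4\}$, and we do not decide between the two values. The value $3$ would follow from Theorem \ref{thm:rows} for singular threefolds. We also leave open the upper bound for $p=2$, which would follow from Theorem \ref{thm:FRS} in characteristic $2$.
\end{rem}

\end{document}
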